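\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bfA}{\mathbf A}
\newcommand{\bfI}{\mathbf I}
\newcommand{\bfM}{\mathbf M}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bfu}{\mathbf u}
\newcommand{\bfv}{\mathbf v}
\newcommand{\tM}{\widetilde{\mathbf M}}
\newcommand{\tU}{\widetilde{\mathbf U}}
\newcommand{\tu}{\widetilde{\mathbf u}}
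\newcommand{\one}[1]{\mathbf 1[#1]}

\title{Breaking the $\nnz(\bfA)\cdot k$ Barrier for Spectral Low Rank Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Block Krylov iteration finds a $(1+\eps)$-approximate rank $k$ approximation in the spectral norm in time roughly $\nnz(\bfA)k/\sqrt\eps$. For a sparse square matrix, no polynomially faster algorithm was known unless the matrix is nearly dense or its spectrum or singular vectors have special structure. We show that the factor of $k$ is not inherent. For every constant $\gamma>0$ there is a $\delta>0$ such that, for all $k\ge n^\gamma$,
\begin{enumerate}[label={(\arabic*)}]
\item a $(1+\eps)$-approximate spectral low rank approximation of an \emph{arbitrary} matrix with at most $n$ rows and columns can be computed, up to an additive error of $\norm{\bfA}_F/\poly(n)$, in time $\tilde O(\nnz(\bfA)k^{1-\delta}/\sqrt\eps+nk^2/\eps)$, and
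\item an $n\times n$ integer matrix with any sparsity pattern can be multiplied exactly by $k$ vectors in time $\tilde O(\nnz(\bfA)k^{1-\delta}+n^{1+\gamma}k)$.
\end{enumerate}
The first result is built on the second. It shows that the known lower bound of $\Omega(k/\sqrt\eps)$ matrix-vector products does not determine the running time of the problem. The saving $\delta$ is very small, and we do not reach input sparsity time.
\end{abstract}

\section{Introduction}

A basic way to compress a large matrix $\bfA\in\R^{n\times d}$ is to replace it by a product $\mb Z\mb Y^\top$ of two matrices with $k$ columns each. The best such product is the truncated singular value decomposition $\bfA_k$, which is expensive to compute, so one settles for a product whose error is within a $(1+\eps)$ factor of optimal. When the error is measured in the Frobenius norm, this takes only $O(\nnz(\bfA))+(n+d)\poly(k/\eps)$ time \cite{CW13}. On noisy data, however, the Frobenius error is dominated by the many small singular values, and a near-optimal solution may miss the top singular vectors entirely. The spectral norm does not have this weakness.

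\begin{definition}[Spectral low rank approximation]\label{def:lra}
A pair $\mb Z\in\R^{n\times k}$, $\mb Y\in\R^{d\times k}$ is an \emph{$(\eps,\xi)$-approximation} of $\bfA\in\R^{n\times d}$ if
\[
\norm{\bfA-\mb Z\mb Y^\top}_2\le(1+\eps)\norm{\bfA-\bfA_k}_2+\xi\norm{\bfA}_F .
\]
\end{definition}

The parameter $\xi$ plays the role of machine precision, and our running time depends on it only polylogarithmically. Whenever $\sigma_1(\bfA)/\sigma_{k+1}(\bfA)\le\poly(n/\eps)$, the second term can be absorbed into the first at no further cost.

The standard algorithm for this problem is the block Krylov method of Musco and Musco \cite{MM15}, which achieves $\xi=0$ in exact arithmetic and runs in time
\begin{equation}\label{eq:mm}
\tilde O\left(\frac{\nnz(\bfA)k}{\sqrt\eps}+\frac{nk^2}{\eps}\right).
\end{equation}
Woodruff \cite[Open Question 1]{Woo14} asked whether the leading term can be brought down to $\nnz(\bfA)$, at the price of an additive $n\poly(k/\eps)$. Woodruff and Yasuda \cite{WY22} removed the factor of $k$ under the promise that the top $k$ singular vectors are sparse. For general inputs the evidence has pointed the other way: any algorithm that accesses $\bfA$ through matrix-vector products needs $\Omega(\min\{d,k/\sqrt\eps\})$ of them when $n\geq d$ \cite{ZWZ26}, following earlier lower bounds of \cite{SER18,BN23}.

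\subsection{Spectral Low Rank Approximation for General Matrices}

Our main result lowers the exponent of $k$ in the leading term of \eqref{eq:mm}, for every polynomially large rank and with no assumption on the matrix.

\begin{theorem}[Spectral low rank approximation]\label{thm:lra}
For every constant $\gamma\in(0,1)$ there is a constant $\delta>0$ with the following property. Let $\bfA\in\R^{n\times d}$ with $n\ge d$, let $n^\gamma\le k<d$, and let $\eps,\xi\in(0,1/2)$. Then there is a randomized algorithm which outputs an $(\eps,\xi)$-approximation of $\bfA$ with probability at least $0.99$, in time
\[
O\left(\frac{\nnz(\bfA)k^{1-\delta}}{\sqrt\eps}+\frac{nk^2}{\eps}\right)\log^3\frac{n}{\eps\xi}.
\]
\end{theorem}

Up to logarithmic factors, the second term is the same as in \eqref{eq:mm}. We therefore gain a polynomial factor whenever the first term of \eqref{eq:mm} polynomially dominates the second. For example, if $\nnz(\bfA)=n^{1.3}$, $k=n^{0.1}$ and $\eps$ is constant, the running time drops from $n^{1.4}$ to $n^{1.4-\Omega(1)}$. The condition $k\ge n^\gamma$ is natural, since for $k=n^{o(1)}$ there is no polynomial factor in $k$ to save.

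\begin{table}[h]
\centering
\begin{tabular}{ccc}
Reference & Leading Term & Assumption\\
\hline
\cite{MM15} & $\nnz(\bfA)k/\sqrt\eps$ & None\\
\cite{WY22} & $\nnz(\bfA)/\sqrt\eps$ & Top $k$ singular vectors are sparse\\
Theorem \ref{thm:lra} & $\nnz(\bfA)k^{1-\delta}/\sqrt\eps$ & $k\ge n^\gamma$, for any constant $\gamma>0$
\end{tabular}
\caption{Running times for spectral low rank approximation, up to logarithmic factors.}
\end{table}

\begin{remark}
Theorem \ref{thm:lra} falls short of the input sparsity time asked for in \cite{Woo14}. Our proof gives only $\delta=2^{-O(\gamma^{-1}\log(2/\gamma))}$, the hidden constants are far too large for practical use, and the factor $1/\sqrt\eps$ is unchanged. We leave open whether $k^{1-\delta}$ can be replaced by $k^{o(1)}$.
\end{remark}

Our algorithm still performs about $k/\sqrt\eps$ matrix-vector products, as it must, but it evaluates $k$ of them at once for less than the cost of doing them separately. The routine for this works on integers, so we need a Krylov method that tolerates rounding. We give one in Section \ref{sec:lra}.

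\subsection{Multiplying a Sparse Matrix by Many Vectors}

\begin{theorem}[Sparse-dense matrix multiplication]\label{thm:spmm}
For every constant $\gamma\in(0,1)$ there is a constant $\delta\in(0,\gamma]$ with the following property. Let $n^\gamma\le k\le n$, and let $\bfA\in\Z^{n\times n}$ and $\mb Y\in\Z^{n\times k}$ have $b$-bit entries. Then $\bfA\mb Y$ can be computed deterministically, on a word RAM with $O(\log(nb))$-bit words, in time
\[
O\left(b^2\left(\frac{\nnz(\bfA)k}{n^{\delta}}+n^{1+\gamma}k\right)\right).
\]
\end{theorem}

The closest earlier result is the thin matrix product algorithm of Alman and Vassilevska Williams \cite{AV26}. For $k\le n^{1/18}$, it computes any $m$ prescribed entries of the product of an $n\times k$ and a $k\times n$ matrix in time $O(mk^{0.437}+n^2/k^{0.063})$. Majdoddin \cite{Maj26} improved these exponents and the range of $k$. Run in reverse, such an algorithm multiplies a matrix with $m$ nonzero entries by $k$ vectors. Because of the second term, this helps only when $m\ge n^2/k^{O(1)}$. Theorem \ref{thm:spmm} has a smaller saving, but it gives one at every density $m=n^{1+\Omega(1)}$.

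\subsubsection{Overview of Techniques}

If we flatten $\mb Y$ into a vector, then the entry $\bfA_{i,j}$ acts on it through the rank $k$ matrix $\mb T_{ij}=\bfe_i\bfe_j^\top\otimes\bfI_k$. We look for a decomposition
\[
\mb T_{ij}=\mb U^\top\mb D_{ij}\mb V+\mb P_{ij},
\]
where $\mb U$ and $\mb V$ do not depend on $(i,j)$, $\mb D_{ij}$ is a sparse diagonal matrix, and $\mb P_{ij}$ has rank much less than $k$. The first summands of all nonzero entries add up to a single diagonal matrix, which we build once and reuse for further columns. Only the $\mb P_{ij}$ are paid for entry by entry. This split into shared and private products comes from \cite{AV26}. The difficulty is to make the number of shared products, that is, the number of rows of $\mb U$ and $\mb V$, almost linear in $n$ rather than almost quadratic. We use three ideas.

The first is to let the rows of $\mb U$ and $\mb V$ be evaluations of polynomials. On the left we use a Reed--Muller code in which the index $i$ is recovered from any line in a certain direction, wherever that line is based. On the right we design polynomials whose restrictions to any $s$-dimensional grid of ``slope'' $j$ have a gap. The data of index $j$ appears as monomials of degree exactly $h$, and everything else has degree at most $h-\mu$. In high dimension there are exponentially fewer monomials of the second kind than of the first. Summing over a line of such grids therefore produces $\mb T_{ij}$, plus an error of small rank.

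The second idea bounds the number of evaluation points. Over the integers, our lines and grids may cover too many points. Modulo a prime $p$ they all fall into $\{0,\dots,p-1\}^r$, and we can take $p$ small enough that this set has almost linear size. Working modulo $p^\nu$ multiplies the number of points by a factor that grows with $\nu$. By spreading the required precision over many primes, we keep this factor below the saving in rank.

The third idea deals with the factors of $\mb P_{ij}$, which are dense and depend on both $i$ and $j$. We cut each index into $L$ digits and apply the decomposition to one digit at a time, stopping at the first digit where the low rank term is chosen. Dense factors are then needed for a single digit only, and we can precompute all of them at an overhead of $n^{O(1/L)}$.

The details are in Section \ref{sec:spmm}.

\subsection{Other Related Work}

\paragraph{Dense matrices.} Fast rectangular matrix multiplication \cite{Cop82,VXXZ24} multiplies an $n\times n$ matrix by $n^{0.32}$ vectors in time $n^{2+o(1)}$. Kacham and Woodruff \cite{KW24} use it to speed up Krylov methods on dense inputs. It gives nothing when $\nnz(\bfA)k\le n^2$.

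\paragraph{Sources of our techniques.} Decoding a polynomial along a line goes back to \cite{BF90}. Confining unwanted data to a low dimensional space is known as interference alignment, and is used to reduce the download cost of private information retrieval \cite{SJ16,JSJ19,FIKW22}. Shrinking the set of evaluation points by reducing modulo small primes is due to Kedlaya and Umans \cite{KU11}, and a version with prime powers appears in \cite{BGGKU22}. Viewing an inexact Krylov method as an exact one on a nearby matrix is classical \cite{Gre89}.

\subsection{Notation}

We write $\sigma_1(\bfA)\ge\sigma_2(\bfA)\ge\dots$ for the singular values, so that $\norm{\bfA-\bfA_k}_2=\sigma_{k+1}(\bfA)$. The number of nonzero entries is $\nnz(\bfA)$, the Kronecker product is $\otimes$, and $\one{\cdot}$ is the indicator of a statement. We let $\N=\{0,1,\dots\}$. For $a\in\N^r$ we use the multi-index notation $|a|=\sum_\ell a_\ell$, $a!=\prod_\ell a_\ell!$, $z^a=\prod_\ell z_\ell^{a_\ell}$ and $\binom za=\prod_\ell\binom{z_\ell}{a_\ell}$. Constant factors in running times may depend on $\gamma$, but constants hidden in exponents are absolute.

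As in \cite{MM15}, Theorem \ref{thm:lra} counts operations on real numbers at unit cost, and charges $O(t^3)$ to diagonalize a symmetric $t\times t$ matrix. Real arithmetic is used only for scaling, rounding and dense linear algebra. The speedup itself comes from Theorem \ref{thm:spmm}, which uses only short words.

\section{Preliminaries}

\subsection{Eigenvectors and Gaussian Matrices}

\begin{lemma}\label{lem:approx-eig}
Let $\bfM$ be symmetric, let $g>0$, and suppose that $\norm{\bfM\bfu-\theta\bfu}_2\le\eta$. Then the projection of $\bfu$ onto the eigenvectors of $\bfM$ with eigenvalue at most $\theta-g$ has norm at most $\eta/g$.
\end{lemma}
\begin{proof}
The matrix $\bfM-\theta\bfI$ commutes with this projection, and stretches every vector in its range by a factor of at least $g$.
\end{proof}

\begin{lemma}\label{lem:gauss}
Let $\mb U\in\R^{n\times k}$ have orthonormal columns and let $\mb G\in\R^{n\times k}$ have independent standard Gaussian entries. With probability at least $0.99$, $\norm{\mb G}_2\le15n$ and $\sigma_k(\mb U^\top\mb G)\ge1/(200k^{3/2})$.
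\end{lemma}
\begin{proof}
By Markov's inequality applied to $\norm{\mb G}_F^2$, the first bound fails with probability at most $1/225$. The distance from a row of $\mb U^\top\mb G$ to the span of the other rows is distributed as $|\mc N(0,1)|$, so with probability at least $1-1/200$ all $k$ distances are at least $1/(200k)$. Their reciprocals are the column norms of $(\mb U^\top\mb G)^{-1}$.
\end{proof}

The Chebyshev polynomial $T_q$ has degree $q$, satisfies $|T_q|\le1$ on $[-1,1]$, and satisfies $T_q(1+y)\ge\frac12(1+\sqrt{2y})^q$ for $y\ge0$. In particular, for $\eps\in(0,1)$,
\begin{equation}\label{eq:cheb}
T_q(x)\ge2^{q\sqrt\eps/2-1}\qquad\text{for all }x\ge1+\eps/5.
\end{equation}

\subsection{Interpolation Modulo Prime Powers}

For a function $f$ on $\Z^r$ and $a\in\N^r$, the finite difference of order $a$ at the origin is
\[
\Delta^af=\sum_{0\le a'\le a}(-1)^{|a-a'|}\binom a{a'}f(a').
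\]
We use two standard facts. First, $\Delta^a(z^{a})=a!$, while $\Delta^a(z^{a'})=0$ if $a'_\ell<a_\ell$ for some $\ell$. Second, every polynomial $f$ of total degree less than $\nu$ satisfies Newton's formula $f(u)=\sum_{|a|<\nu}\binom ua\Delta^af$ for $u\in\Z^r$. Both facts are identities between integers when $f$ is a monomial, so they hold over every commutative ring.

The next lemma is a variant of the modular reduction in \cite{KU11,BGGKU22}. It places no restriction on the degree.

\begin{lemma}[Reducing the evaluation points]\label{lem:reduce}
Let $\mc R$ be a commutative ring in which $p^\nu=0$. Write $z\in\Z^r$ as $z=\bar z+pu$ with $\bar z\in\{0,\dots,p-1\}^r$. There are integers $c_a(u)$ such that every $f\in\mc R[z_1,\dots,z_r]$ satisfies
\[
f(z)=\sum_{a\in\N^r,\ |a|<\nu}c_a(u)\,f(\bar z+pa).
\]
\end{lemma}
\begin{proof}
Regard $f(\bar z+pu)$ as a polynomial in $u$. Its terms of degree at least $\nu$ have coefficients divisible by $p^\nu$, so they vanish. Apply Newton's formula and expand the finite differences.
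\end{proof}

We also need that the primes in $(P,2P]$ have a large product. Rosser and Schoenfeld \cite{RS62} show that $0.84x<\sum_{p\le x}\ln p<1.02x$ for $x\ge101$. Hence
\begin{equation}\label{eq:primes}
\sum_{P<p\le2P}\ln p\ge P/2\qquad\text{for }P\ge101.
\end{equation}

\section{Spectral Low Rank Approximation}\label{sec:lra}

In this section, we derive Theorem \ref{thm:lra} from Theorem \ref{thm:spmm}. We scale the input so that $\norm{\bfA}_F=1$, and set $\bfM=\bfA\bfA^\top$.

\subsection{Approximate Block Products}

\begin{lemma}\label{lem:products}
Let $\zeta\in(0,1/2)$, and let $\mb X$ have $n$ rows, at most $k$ columns, and $\norm{\mb X}_2\le1$. Then $\bfM\mb X$ and $\bfA^\top\mb X$ can be computed up to spectral norm error $\zeta$ in time
$O\big((\nnz(\bfA)k^{1-\delta}+nk^2)\log^2(n/\zeta)\big)$.
\end{lemma}
\begin{proof}
Round the entries of $\bfA$ and $\mb X$ to multiples of $2^{-b}$, where $b=\lceil\log_2(7n/\zeta)\rceil$. This takes $O(b)$ operations per entry and creates no new nonzeros. Each matrix changes by at most $n2^{-b}\le1$ in norm, so a product of at most three of them changes by at most $7n2^{-b}\le\zeta$. After padding with zeros, we multiply the rounded matrices exactly with at most two calls to Theorem \ref{thm:spmm} on $O(b)$-bit integers. Since $n^\gamma\le k\le n$, we have $k/n^\delta\le k^{1-\delta}$ and $n^{1+\gamma}k\le nk^2$.
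\end{proof}

Let $C$ be a sufficiently large absolute constant, and set
\[
H=\frac n{\eps\xi},\qquad q=\left\lceil\frac{C\log_2H}{\sqrt\eps}\right\rceil,\qquad\eta=H^{-C},\qquad\zeta=\frac{\eta}{2(q+1)}.
\]

\begin{algorithm}[H]
\caption{Block Krylov iteration with approximate products}\label{alg:krylov}
{\bf Input}: $\bfA\in\R^{n\times d}$ with $\norm{\bfA}_F=1$, rank $k$, accuracy parameters $\eps,\xi$\\
{\bf Output}: $\mb Z\in\R^{n\times k}$ and $\mb Y\in\R^{d\times k}$
\begin{algorithmic}[1]
\STATE Draw a standard Gaussian $\mb G\in\R^{n\times k}$ and let $\mb Q_1$ be an orthonormal basis for its range
\FOR{$t=1$ to $q+1$}
\STATE Compute $\mb W_t$ with $\norm{\mb W_t-\bfM\mb Q_t}_2\le\zeta$ (Lemma \ref{lem:products})
\STATE Let $\mb\Pi_t=\sum_{t'\le t}\mb Q_{t'}\mb Q_{t'}^\top$, kept in factored form
\STATE If $t\le q$, let $\mb Q_{t+1}$ be an orthonormal basis (possibly empty) for the range of $(\bfI-\mb\Pi_t)\mb W_t$
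\ENDFOR
\STATE Let $\mb Q=[\mb Q_1,\dots,\mb Q_{q+1}]$, $\mb W=[\mb W_1,\dots,\mb W_{q+1}]$ and $\mb B=(\mb Q^\top\mb W+\mb W^\top\mb Q)/2$
\STATE Let $\mb Z$ be $\mb Q$ times the top $k$ orthonormal eigenvectors of $\mb B$
\STATE Compute $\mb Y$ with $\norm{\mb Y-\bfA^\top\mb Z}_2\le\zeta$ (Lemma \ref{lem:products}) and return $(\mb Z,\mb Y)$
\end{algorithmic}
\end{algorithm}

We write $\mc K$ for the range of $\mb Q$, and $\lambda=\sigma_{k+1}(\bfA)^2+\xi^2/4$. We call a quantity \emph{negligible} if it is at most $H^{O(1)-C/2}$, where the $O(1)$ does not depend on $C$. Since $n\le H$ and $1/(\eps\lambda)\le4H^2$, a negligible quantity stays negligible when multiplied by either of these.

\subsection{Capturing the Large Singular Vectors}

We first show that $\mc K$ contains an exact Krylov space of a nearby matrix.

\begin{lemma}\label{lem:backward}
There is a symmetric $\tM$ with $\norm{\tM-\bfM}_2\le\eta$ such that $f(\tM)\bfv\in\mc K$ for every $\bfv$ in the range of $\mb G$ and every polynomial $f$ of degree at most $q$.
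\end{lemma}
\begin{proof}
Decompose $\R^n$ into the ranges of $\mb Q_1,\dots,\mb Q_{q+1}$ and the orthogonal complement of $\mc K$, in this order. Let $\tM$ be the block tridiagonal part of $\bfM$. For $t\le q$, it maps the range of $\mb\Pi_t$ into the range of $\mb\Pi_{t+1}$, which gives the second claim. Moreover, $\bfM-\tM=\mb E+\mb E^\top$ for $\mb E=\sum_{t\le q}(\bfI-\mb\Pi_{t+1})\bfM\mb Q_t\mb Q_t^\top$. Since $(\bfI-\mb\Pi_{t+1})\mb W_t=0$, each summand has norm at most $\zeta$.
\end{proof}

The matrix $\tM$ depends on $\mb G$, so we cannot simply apply the analysis of \cite{MM15} to it. We instead condition on the event of Lemma \ref{lem:gauss} for $\mb U=\mb U_k$, the matrix of the top $k$ eigenvectors of $\bfM$, and argue deterministically from there.

\begin{lemma}\label{lem:capture}
Every unit eigenvector $\bfu$ of $\bfM$ with eigenvalue greater than $(1+\eps)\lambda$ is at negligible distance from $\mc K$.
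\end{lemma}
\begin{proof}
Let $\theta=(1+\eps/4)\lambda$, and let the columns of $\tU$ be orthonormal eigenvectors of $\tM$ for all of its eigenvalues greater than $\theta$. Each column is an eigenvector of $\bfM$ up to a residual of $\eta$. By Lemma \ref{lem:approx-eig}, $\norm{(\bfI-\mb U_k\mb U_k^\top)\tU}_2\le4\sqrt n\,\eta/(\eps\lambda)$, which is negligible. Thus, for every unit vector $\mb x$,
\[
\norm{\mb G^\top\tU\mb x}_2\ge\sigma_k(\mb U_k^\top\mb G)\norm{\mb U_k^\top\tU\mb x}_2-\norm{\mb G}_2\norm{(\bfI-\mb U_k\mb U_k^\top)\tU}_2\ge\frac1{400k^{3/2}}.
\]
So $\tU^\top\mb G$ has a right inverse of norm at most $400k^{3/2}$.

Now let $\tu$ be a column of $\tU$ with eigenvalue $\tilde\theta\ge(1+\eps/2)\lambda\ge(1+\eps/5)\theta$. Using the right inverse, we find a vector $\bfv=\tu+\bfv'$ in the range of $\mb G$, with $\tU^\top\bfv'=0$ and $\norm{\bfv'}_2\le\norm{\bfv}_2\le6000nk^{3/2}$. The eigenvalues of $\tM$ orthogonal to $\tU$ lie in $[-\eta,\theta]\subseteq[-\theta,\theta]$. For $f(x)=T_q(x/\theta)$, the vector $f(\tM)\bfv/f(\tilde\theta)$ lies in $\mc K$ by Lemma \ref{lem:backward}. By \eqref{eq:cheb}, its distance from $\tu$ is at most $2H^{-C/2}\norm{\bfv'}_2$, which is negligible.

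Finally, we apply Lemma \ref{lem:approx-eig} to $\tM$ and $\bfu$. It shows that $\bfu$ is within distance $2\eta/(\eps\lambda)$ of a combination of at most $n$ such vectors $\tu$, with coefficients of absolute value at most $1$.
\end{proof}

\subsection{Extracting the Approximation}

\begin{proof}[Proof of Theorem \ref{thm:lra}]
Let $\bfu$ be a unit eigenvector of $\bfM$ with eigenvalue $\theta_{\bfu}>(1+\eps)\lambda$, and let $\tau$ be its distance from $\mc K$. Let $\mb y=\mb Q^\top\bfu$. Since $\norm{\mb B-\mb Q^\top\bfM\mb Q}_2\le\sqrt{q+1}\,\zeta\le\eta$ and $\norm{\bfM}_2\le1$,
\[
\norm{\mb B\mb y-\theta_{\bfu}\mb y}_2\le\eta+\norm{\mb Q^\top\bfM(\mb Q\mb Q^\top\bfu-\bfu)}_2\le\eta+\tau.
\]
By the Cauchy interlacing theorem, the eigenvalues of $\mb B$ after the $k$th are at most $\lambda+\eta\le(1+\eps/2)\lambda$. Lemma \ref{lem:approx-eig} then gives
\[
\norm{(\bfI-\mb Z\mb Z^\top)\bfu}_2\le\tau+\frac{2(\eta+\tau)}{\eps\lambda},
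\]
which is negligible by Lemma \ref{lem:capture}. Let $\mb U_+$ consist of orthonormal eigenvectors of $\bfM$ for all eigenvalues greater than $(1+\eps)\lambda$. Then,
\[
\norm{\bfA-\mb Z\mb Y^\top}_2\le\norm{(\bfI-\mb U_+\mb U_+^\top)\bfA}_2+\norm{(\bfI-\mb Z\mb Z^\top)\mb U_+}_2+\zeta.
\]
The first term is at most $\sqrt{(1+\eps)\lambda}\le(1+\eps)\sigma_{k+1}(\bfA)+3\xi/4$. The other two are negligible, so they sum to at most $\xi/4$ when $C$ is large enough.

For the running time, we call Lemma \ref{lem:products} $q+2$ times with $\log(n/\zeta)=O(\log H)$. The matrix $\mb Q$ has at most $\min\{n,k(q+1)\}$ columns, so all dense steps take $O(nk^2q^2)$ time. These sum to the claimed bound.
\end{proof}

\section{Sparse-Dense Matrix Multiplication}\label{sec:spmm}

We now prove Theorem \ref{thm:spmm}. Fix an integer $L\ge20$, which will be the number of digits in an index, and define the constants
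\[
M=L^{12L},\qquad P=L^{12}M=M^{1+1/L},\qquad D=LM,\qquad E=4L^2M.
\]
Let $s$ be a multiple of $LP$ that is sufficiently large in terms of $L$. It will be of order $\log n$. We set
\[
\mu=\frac sL,\quad r=Ls,\quad\nu=\left\lceil\frac{2L^2s\ln P}{P}\right\rceil,\quad W=M^s,\quad N=W^{L-4},\quad g=\frac\mu E,\quad\Gamma=\exp\left(\frac{g}{2L+2}\right).
\]
Here $N$ is the number of values of a digit. We will save a factor of $e^g$ in rank, and all of our losses will be bounded by the much smaller quantity $\Gamma$. Most of this section is devoted to the following identity.

\begin{lemma}[Shared and private products]\label{lem:identity}
There is an integer $\kappa\le W^2$ such that the following holds for every prime $p\in(P,2P]$. There are a commutative ring $\mc R\supseteq\Z/p^\nu\Z$, matrices $\mb U,\mb V$ over $\mc R$ with $N\kappa$ columns and the same number $R\le W^{L+5}$ of rows, and an integer $1\le\rho\le\Gamma e^{-g}\kappa$, such that for all $i,j\in[N]$,
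\[
\mb T_{ij}:=\bfe_i\bfe_j^\top\otimes\bfI_\kappa=\mb U^\top\mb D_{ij}\mb V+\mb P_{ij}.
\]
Here $\mb D_{ij}$ is diagonal with at most $\Gamma\kappa$ nonzero entries, and $\mb P_{ij}$ is a sum of $\rho$ outer products. All of these, including the factors of $\mb P_{ij}$, can be computed in time $W^{O(L)}$. An operation in $\mc R$ takes time $s^{O(1)}$.
\end{lemma}

Fix a prime $p\in(P,2P]$, and note that $p>E>M$. Let $c=r/P$ and $Q=p^c$. We take
\[
\mc R=(\Z/p^\nu\Z)[\omega]/(\chi(\omega)),
\]
where $\chi$ is a monic polynomial of degree $c$ that is irreducible modulo $p$. Since $\mc R/p\mc R$ is a field and $p$ is nilpotent, every element that is nonzero modulo $p$ is invertible.

\subsection{Counting Monomials}

For an integer $h$, consider three sets of exponent vectors:
\begin{align*}
\mc B&=\{\alpha\in\{0,\dots,E\}^s:|\alpha|\le h\},\\
\mc G&=\{\alpha\in\mc B:|\alpha|\le h-\mu\},\\
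\mc E&=\{\alpha\in\mc B:|\alpha|=h\text{, and }\alpha_\ell<D\text{ for at most $\mu$ indices }\ell\}.
\end{align*}
The monomials in $\mc E$ will carry the data, those in $\mc G$ will carry the error, and $\mc B$ will serve as an interpolation grid. We set $\kappa=|\mc E|$.

\begin{lemma}\label{lem:count}
There is an $h$, independent of $p$, for which $|\mc B|\le2(Es+1)\kappa$ and $1\le|\mc G|\le2(Es+1)e^{-g}\kappa$.
\end{lemma}
\begin{proof}
Let $x=1-1/E$ and $Z=\sum_{t=0}^Ex^t\ge E/2$. Draw $\alpha\in\{0,\dots,E\}^s$ with probability $x^{|\alpha|}/Z^s$. Each coordinate is less than $D$ with probability at most $D/Z\le1/(2L)$. By Markov's inequality, with probability at least $1/2$ there are at most $\mu$ such coordinates. Since $|\alpha|$ takes $Es+1$ values, some $h$ satisfies
\[
\frac{\kappa x^h}{Z^s}\ge\frac1{2(Es+1)}.
\]
Probabilities sum to $1$, so $|\mc B|x^h\le Z^s$ and $|\mc G|x^{h-\mu}\le Z^s$. Both upper bounds follow, using $x^\mu\le e^{-g}$. Finally, $\mc E$ is nonempty, so $h\ge(s-\mu)D\ge\mu$ and $0\in\mc G$.
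\end{proof}

We fix this $h$. Note that $\kappa\le|\mc B|\le(E+1)^s\le W^2$. For $\alpha\in\mc E$ and $\sigma\in\mc B$, let $w_\alpha(\sigma)=(-1)^{|\alpha-\sigma|}\binom\alpha\sigma/\alpha!$ if $\sigma\le\alpha$, and let $w_\alpha(\sigma)=0$ otherwise. This is an element of $\mc R$ because $E<p$. If $\alpha'\neq\alpha$ are both in $\mc E$, then $|\alpha'|=|\alpha|$ forces $\alpha'_\ell<\alpha_\ell$ for some $\ell$. Therefore,
\begin{equation}\label{eq:dual}
\sum_{\sigma\in\mc B}w_\alpha(\sigma)\,\sigma^{\alpha'}=\frac{\Delta^\alpha(\sigma^{\alpha'})}{\alpha!}=\one{\alpha=\alpha'}\qquad\text{for all }\alpha,\alpha'\in\mc E.
\end{equation}

\subsection{Encoding the Row Index}

\begin{lemma}[Decoding from any base point]\label{lem:left}
There are polynomials $F_i\in\mc R[z_1,\dots,z_r]$ for $i\in[N]$, a set $\Omega$ of size $Q$, weights $\lambda_t\in\mc R$, and offsets $o_{i,t}\in\Z^r$, such that for all $i,i'\in[N]$ and $z\in\Z^r$,
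\[
\sum_{t\in\Omega}\lambda_tF_{i'}(z+o_{i,t})=\one{i=i'}.
\]
\end{lemma}
\begin{proof}
Let $\Omega=\{\sum_{b<c}a_b\omega^b:0\le a_b<p\}\subseteq\mc R$. Differences of distinct elements of $\Omega$ are invertible. Fix $\Omega'\subseteq\Omega$ of size $\lfloor Q/P\rfloor$. For large $s$,
\[
|\Omega'|^{P-1}\ge\frac{p^{r(1-1/P)}}{(2P)^P}\ge\frac{W^{L-1}}{(2P)^P}\ge N,
\]
so we may assign distinct points $\theta_i\in\{1\}\times(\Omega')^{P-1}\subseteq\mc R^P$ to the indices $i\in[N]$. Define
\[
\hat F_i(y)=y_1^{\,Q-1-(P-1)(|\Omega'|-1)}\prod_{a=2}^P\ \prod_{t\in\Omega'\setminus\{\theta_{i,a}\}}\frac{y_a-ty_1}{\theta_{i,a}-t}.
\]
This polynomial is homogeneous of degree $Q-1$, and $\hat F_{i'}(\theta_i)=\one{i=i'}$. Hence, for any $y\in\mc R^P$, the univariate polynomial $t\mapsto\hat F_{i'}(y+t\theta_i)$ has degree at most $Q-1$, and its coefficient of $t^{Q-1}$ is $\one{i=i'}$. By Lagrange interpolation, this coefficient equals $\sum_{t\in\Omega}\lambda_t\hat F_{i'}(y+t\theta_i)$, where $\lambda_t=\prod_{t'\in\Omega\setminus\{t\}}(t-t')^{-1}$.

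To pass to integer points, split $z\in\Z^r$ into $P$ groups of $c$ coordinates, and read each group as the coefficients of $1,\omega,\dots,\omega^{c-1}$. This defines a surjection $\pi:\Z^r\to\mc R^P$ whose coordinates are linear forms over $\mc R$. Let $F_i=\hat F_i\circ\pi$, and choose $o_{i,t}\in\{0,\dots,p^\nu-1\}^r$ with $\pi(o_{i,t})=t\theta_i$.
\end{proof}

\subsection{Encoding the Column Index}

Let $\Sigma=\{0,\dots,M-1\}^L$. A Hamming ball of radius $3\mu$ in $\Sigma^s$ contains at most $2^s|\Sigma|^{3\mu}\le W^4$ words, while $|\Sigma^s|=W^L$. A greedy choice therefore gives $N$ words in $\Sigma^s$, any two of which differ in at least $3\mu$ positions. We identify each column index $j\in[N]$ with one such word $(j_1,\dots,j_s)$.

We now split $z\in\Z^r$ in a different way, into $s$ groups $z_1,\dots,z_s\in\Z^L$. For $\sigma=(\sigma_1,\dots,\sigma_s)$, we write $\sigma\circ j=(\sigma_1j_1,\dots,\sigma_sj_s)$, which has $r$ coordinates.

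\begin{lemma}[Aligning the error]\label{lem:right}
There are polynomials $V_{j,\alpha}(z,\sigma)$ over $\mc R$, for $j\in[N]$ and $\alpha\in\mc E$, with the following property. For all $j,j'\in[N]$, $\alpha\in\mc E$ and $o\in\Z^r$,
\[
V_{j',\alpha}(o+\sigma\circ j,\ \sigma)-\one{j=j'}\,\sigma^\alpha,
\]
regarded as a polynomial in $\sigma$, is a linear combination of the monomials $\sigma^\beta$ with $\beta\in\mc G$.
\end{lemma}
\begin{proof}
Since $M<p$, Lagrange interpolation gives, for each $a\in\Sigma$, a polynomial $G_a$ in $L$ variables of degree at most $D$ with $G_a(a')=\one{a=a'}$ for all $a'\in\Sigma$. Let $\hat G_a(y,t)=t^DG_a(y/t)$ be its homogenization. Fix $j'$ and $\alpha$, and let $\Lambda=\{\ell\in[s]:\alpha_\ell\ge D\}$. For $\ell\in\Lambda$, define
\[
f_\ell=\sigma_\ell^{\alpha_\ell-D}\,\hat G_{j'_\ell}(z_\ell,\sigma_\ell),\qquad\bar f_\ell=\sigma_\ell^{\alpha_\ell}-f_\ell.
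\]
For $I\subseteq\Lambda$, let
\[
X_I=\prod_{\ell\notin\Lambda}\sigma_\ell^{\alpha_\ell}\prod_{\ell\in I}\bar f_\ell\prod_{\ell\in\Lambda\setminus I}f_\ell,\qquad\text{and set}\qquad V_{j',\alpha}=\sum_{I\subseteq\Lambda,\ |I|<\mu}X_I.
\]
Note that the sum of $X_I$ over \emph{all} $I\subseteq\Lambda$ is $\sigma^\alpha$.

Substitute $z=o+\sigma\circ j$. Then $f_\ell$ becomes a polynomial in the single variable $\sigma_\ell$, of degree at most $\alpha_\ell$. Its coefficient of $\sigma_\ell^{\alpha_\ell}$ is $G_{j'_\ell}(j_\ell)=\one{j_\ell=j'_\ell}$. Say that a factor \emph{drops} if its degree is less than $\alpha_\ell$. Thus $\bar f_\ell$ drops when $j_\ell=j'_\ell$, and $f_\ell$ drops when $j_\ell\ne j'_\ell$. If at least $\mu$ factors of $X_I$ drop, then every monomial $\sigma^\beta$ of $X_I$ has $\beta\le\alpha$ and $|\beta|\le h-\mu$, so $\beta\in\mc G$.

If $j=j'$, then $V_{j',\alpha}-\sigma^\alpha=-\sum_{|I|\ge\mu}X_I$, and in each term the $|I|\ge\mu$ factors $\bar f_\ell$ drop. If $j\ne j'$, then the two words differ in at least $3\mu$ positions, at least $2\mu$ of which lie in $\Lambda$. When $|I|<\mu$, more than $\mu$ of these positions lie in $\Lambda\setminus I$, and the factor $f_\ell$ drops at each of them.
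\end{proof}

\subsection{Assembling the Identity}

Let $J=|\{a\in\N^r:|a|<\nu\}|$ be the number of terms in Lemma \ref{lem:reduce}. We first check that our losses are small.

\begin{lemma}\label{lem:overhead}
We have $2(Es+1)QJ\le\Gamma\le W$.
\end{lemma}
\begin{proof}
Since $r/\nu\le P/4$, we have $J\le\binom{r+\nu}{\nu}\le(e(1+r/\nu))^\nu\le P^\nu$. Also, $\ln Q\le Ls\ln(2P)/P$. So for large $s$,
\[
\ln\big(2(Es+1)QJ\big)\le\frac{4L^2s\ln^2P}{P}\le\frac{s}{8L^3(L+1)M}=\ln\Gamma.
\]
As $P=L^{12}M$ and $\ln P=12(L+1)\ln L$, the second inequality is equivalent to $4608(L+1)^3\ln^2L\le L^7$, which holds for $L\ge20$. Finally, $\Gamma\le e^s\le W$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:identity}]
We index the coordinates of $\mc R^{N\kappa}$ by $[N]\times\mc E$. For $\sigma\in\mc B$ and $z\in\Z^r$, define vectors $\bfu(z,\sigma)$ and $\bfv(z,\sigma)$ by
\[
\bfu(z,\sigma)_{(i,\alpha)}=w_\alpha(\sigma)F_i(z),\qquad\bfv(z,\sigma)_{(j,\alpha)}=V_{j,\alpha}(z,\sigma).
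\]
Fix $i,j\in[N]$, write $z_{t,\sigma}=o_{i,t}+\sigma\circ j$, and consider the matrix
\begin{equation}\label{eq:S}
\mb S_{ij}=\sum_{\sigma\in\mc B}\sum_{t\in\Omega}\lambda_t\,\bfu(z_{t,\sigma},\sigma)\,\bfv(z_{t,\sigma},\sigma)^\top.
\end{equation}

\paragraph{The Private Part.} By Lemma \ref{lem:right} with $o=o_{i,t}$, there are vectors $\boldsymbol\psi_{t,\beta}$, not depending on $\sigma$, such that
\[
\bfv(z_{t,\sigma},\sigma)=\sum_{\alpha'\in\mc E}\sigma^{\alpha'}\bfe_{(j,\alpha')}+\sum_{\beta\in\mc G}\sigma^\beta\boldsymbol\psi_{t,\beta}.
\]
By Lemma \ref{lem:left} with $z=\sigma\circ j$,
\[
\sum_{t\in\Omega}\lambda_t\,\bfu(z_{t,\sigma},\sigma)=\sum_{\alpha\in\mc E}w_\alpha(\sigma)\,\bfe_{(i,\alpha)}.
\]
We substitute the first formula into \eqref{eq:S}. Its first sum does not depend on $t$, so the second formula applies to that part, and we get
\[
\mb S_{ij}=\sum_{\alpha,\alpha'\in\mc E}\Big(\sum_{\sigma\in\mc B}w_\alpha(\sigma)\sigma^{\alpha'}\Big)\bfe_{(i,\alpha)}\bfe_{(j,\alpha')}^\top+\sum_{t\in\Omega}\sum_{\beta\in\mc G}\Big(\lambda_t\sum_{\sigma\in\mc B}\sigma^\beta\,\bfu(z_{t,\sigma},\sigma)\Big)\boldsymbol\psi_{t,\beta}^\top.
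\]
The first term is $\mb T_{ij}$ by \eqref{eq:dual}. Thus $\mb P_{ij}=\mb T_{ij}-\mb S_{ij}$ is a sum of $\rho=Q|\mc G|$ outer products. Lemmas \ref{lem:count} and \ref{lem:overhead} give $1\le\rho\le\Gamma e^{-g}\kappa$.

\paragraph{The Shared Part.} Let
\[
\mc Z=\{\bar z+pa:\bar z\in\{0,\dots,p-1\}^r,\ a\in\N^r,\ |a|<\nu\}.
\]
Let $\mb U$ and $\mb V$ have rows $\bfu(z,\sigma)^\top$ and $\bfv(z,\sigma)^\top$, indexed by $(z,\sigma)\in\mc Z\times\mc B$. Since $p^r\le(2P)^{Ls}=2^{Ls}W^{L+1}\le W^{L+2}$, the number of rows is at most $p^rJ|\mc B|\le W^{L+5}$.

For fixed $\sigma$, every entry of $\bfu(z,\sigma)\bfv(z,\sigma)^\top$ is a polynomial in $z$ over $\mc R$. By Lemma \ref{lem:reduce}, each outer product in \eqref{eq:S} is therefore an integer combination of $J$ outer products $\bfu(z,\sigma)\bfv(z,\sigma)^\top$ with $z\in\mc Z$. Collecting coefficients, we obtain $\mb S_{ij}=\mb U^\top\mb D_{ij}\mb V$ for a diagonal $\mb D_{ij}$ with at most $|\mc B|QJ\le\Gamma\kappa$ nonzero entries.

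\paragraph{Construction Time.} We find $h$ and $\chi$ by exhaustive search, and the words $j$ greedily. Every remaining quantity is given by an explicit formula involving sums and products over sets of size $W^{O(L)}$. To obtain the $\boldsymbol\psi_{t,\beta}$, we expand the at most $2^s$ products $X_I$, each of which has at most $W^2$ monomials in $\sigma$. There are $W^{O(L)}$ entries to compute, so the total time is $W^{O(L)}$.
\end{proof}

\subsection{The Multiplication Algorithm}

\begin{proof}[Proof of Theorem \ref{thm:spmm}]
Splitting $\bfA$ and $\mb Y$ into their signed binary digits reduces the task to $b^2$ products of matrices with entries in $\{-1,0,1\}$, and does not increase $\nnz(\bfA)$. So assume that the entries are of this form, and that $n$ is large.

Let $L=\lceil C_0/\gamma\rceil$ for a large absolute constant $C_0\geq 20$, and let $s$ be the smallest multiple of $LP$ with $N^L\ge n$. Then $N^L=W^{L^2-4L}=O(n)$, so $s=\Theta(\log n)$ and $W^{O(L)}=n^{O(1/L)}$. We pad the matrices with zeros so that their indices range over $[N]^L$. We process the columns of $\mb Y$ in blocks of
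\[
k_0=\kappa^{L+1}\le W^{2L+2}\le n^\gamma\le k,
\]
so there are at most $2k/k_0$ blocks after padding the last one.

By \eqref{eq:primes},
\[
\ln\prod_{P<p\le2P}p^\nu\ge\frac{\nu P}2\ge L^2s\ln M>\ln(2n).
\]
The entries of $\bfA\mb Y$ lie in $[-n,n]$, so they can be recovered from their residues modulo the numbers $p^\nu$ by the Chinese remainder theorem. The number of primes is a constant. It therefore suffices to multiply $\bfA$ by one block over the ring $\mc R$ of one prime.

\paragraph{Telescoping.} Regard the block as a vector $\mb y\in(\mc R^{N\kappa})^{\otimes L}\otimes\mc R^\kappa$, by pairing the $a$th digit of the row index with the $a$th digit of the column index. The last digit of the column index is left over. Write $\mb i=(i_1,\dots,i_L)$ and $\mb j=(j_1,\dots,j_L)$ for elements of $[N]^L$, and abbreviate $\mb T_a=\mb T_{i_aj_a}$, and similarly $\mb S_a$, $\mb P_a$ and $\mb D_a$. The desired product is
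\[
\sum_{\mb i,\mb j}\bfA_{\mb i,\mb j}\,(\mb T_1\otimes\dots\otimes\mb T_L\otimes\bfI_\kappa)\,\mb y.
\]
Since $\mb T_a=\mb S_a+\mb P_a$,
\begin{equation}\label{eq:telescope}
\mb T_1\otimes\dots\otimes\mb T_L=\mb S_1\otimes\dots\otimes\mb S_L+\sum_{a=1}^L\mb S_1\otimes\dots\otimes\mb S_{a-1}\otimes\mb P_a\otimes\mb T_{a+1}\otimes\dots\otimes\mb T_L.
\end{equation}
Stack the left factors of all the $\mb P_{ij}$, for $i,j\in[N]$, as the rows of a matrix $\mb\Phi$, and the right factors as the rows of $\mb\Psi$. These matrices have $N^2\rho\le W^{2L}$ rows. Then $\mb P_{ij}=\mb\Phi^\top\mb D'_{ij}\mb\Psi$ for a diagonal $\mb D'_{ij}$ with $\rho$ nonzero entries. We handle the $L+1$ terms of \eqref{eq:telescope} separately.

\paragraph{The Shared Term.} The first term contributes
\[
(\mb U^{\otimes L}\otimes\bfI_\kappa)^\top\bigg[\Big(\sum_{\mb i,\mb j}\bfA_{\mb i,\mb j}\,\mb D_1\otimes\dots\otimes\mb D_L\Big)\otimes\bfI_\kappa\bigg](\mb V^{\otimes L}\otimes\bfI_\kappa)\,\mb y.
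\]
We assemble the diagonal matrix in parentheses explicitly. From $1\le\rho\le\Gamma e^{-g}\kappa$ we get $1/\kappa\le\Gamma e^{-g}$, so each nonzero entry of $\bfA$ causes at most
\[
(\Gamma\kappa)^L=\frac{\Gamma^Lk_0}{\kappa}\le\Gamma^{L+1}e^{-g}k_0=e^{-g/2}k_0
\]
updates. Applying the bracketed matrix then takes $R^L\kappa$ multiplications.

\paragraph{The Private Terms.} The $a$th summand contributes
\[
(\mb U^{\otimes(a-1)}\otimes\mb\Phi\otimes\bfI)^\top\bigg[\sum_{\mb i,\mb j}\bfA_{\mb i,\mb j}\,\mb D_1\otimes\dots\otimes\mb D_{a-1}\otimes\mb D'_a\otimes\mb T_{a+1}\otimes\dots\otimes\mb T_L\otimes\bfI_\kappa\bigg](\mb V^{\otimes(a-1)}\otimes\mb\Psi\otimes\bfI)\,\mb y.
\]
We apply the bracketed matrix by enumerating its nonzero entries. Each nonzero entry of $\bfA$ accounts for at most
\[
(\Gamma\kappa)^{a-1}\cdot\rho\cdot\kappa^{L-a+1}\le\Gamma^Le^{-g}k_0\le e^{-g/2}k_0
\]
of them, and each is found and applied in $O(L)$ operations.

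\paragraph{Running Time.} The Kronecker products outside the brackets do not depend on $\bfA$. We apply them one factor at a time, as in Yates's algorithm \cite{Yat37}. Each factor has at most $W^{2L}$ rows and columns, apart from identity factors. Every intermediate vector has length at most $W^{L^2+6L}$, because at most one factor is $\mb\Phi$ or $\mb\Psi$. These steps, together with the construction in Lemma \ref{lem:identity} and the $R^L\kappa$ multiplications above, thus take $W^{L^2+O(L)}=n^{1+O(1/L)}$ operations.

We have $g=s/(4L^3M)$ and $\ln n\le L^2s\ln M$, so
\[
e^{-g/2}\le n^{-2\delta}\qquad\text{for}\qquad\delta=\frac1{16L^5M\ln M}.
\]
Summing over the primes and the blocks, and charging $s^{O(1)}$ for each ring operation, the total time is
\[
O\left(\frac{\nnz(\bfA)k}{n^{2\delta}}+n^{1+O(1/L)}k\right)\log^{O(1)}n.
\]
This is $O(\nnz(\bfA)k/n^\delta+n^{1+\gamma}k)$ when $C_0$ is large enough.
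\end{proof}

\end{document}
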